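\documentclass[leqno,a4paper,10pt]{article}

\usepackage{amsmath,amssymb,amsthm,mathrsfs,bm,stmaryrd}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\swapnumbers
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Corollary}[Lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}
\theoremstyle{remark}
\newtheorem{Example}[Lemma]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Dir}{Dir}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Tan}{Tan}
\DeclareMathOperator{\Der}{D}
\newcommand{\restrict}{\mathbin{\llcorner}}
\newcommand{\Real}[1]{\mathbf{R}^{#1}}
\newcommand{\Haus}[1]{\mathscr{H}^{#1}}
\newcommand{\Leb}[1]{\mathscr{L}^{#1}}
\newcommand{\oball}{\mathbf{U}}
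\newcommand{\cball}{\mathbf{B}}
\newcommand{\mass}{\mathbf{M}}
\newcommand{\cur}[1]{\llbracket #1 \rrbracket}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}

\title{Integrability of the second fundamental form of\\ area minimizing currents in arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the second fundamental form of an area minimizing integral current in $\Real{n}$, of any dimension and codimension, is locally bounded in $L^p$ in terms of the mass alone for every $p<2$. In codimension at least two this range is optimal. We obtain corresponding bounds for all derivatives of the second fundamental form. It follows that area minimizing currents are curvature varifolds, and that their curvatures converge strongly whenever the currents converge weakly. The proof compares the current with smooth minimal discs and uses a small power of the distance between them as a weight in a covering argument.
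\end{abstract}

\paragraph{\small MSC-classes 2020.}{\small 49Q15, 49Q05, 49Q20, 53A10.}
\paragraph{\small Keywords.}{\small area minimizing current, second fundamental form, curvature varifold, higher multiplicity, multiple valued function.}

\section{Introduction}

A varifold with controlled mean curvature has a second order structure at almost every point, even where the multiplicity is high and Allard's regularity theorem \cite{All} does not apply. For integral varifolds of locally bounded first variation this is a theorem of Menne \cite{Men}. Santilli \cite{San} proved it for real densities bounded from below and bounded mean curvature. Stationary integral varifolds are now known to be rectifiable of class $\mathcal{C}^\infty$ \cite{BDF}, and indeed smooth almost everywhere \cite{OAI}. These results produce a second fundamental form $A$ at almost every point, but they do not estimate its size. In order to integrate by parts with $A$, or to pass to the limit in it, one needs to know that $A$ is integrable and, if possible, that its integral is controlled by the mass. Stationarity alone cannot give much here. If Scherk's singly periodic surface is shrunk, its area in the unit ball stays bounded, while $\int |A|^p$ tends to infinity for every $p>1$.

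For area minimizing \emph{hypersurfaces} there is a complete answer. Cheeger and Naber \cite{CN} bounded $\int |A|^p$ by the mass for $p<7$, and Naber and Valtorta \cite{NV} reached the optimal space, weak $L^7$. For currents minimizing modulo $2$, curvature bounds in $L^2$ are the subject of recent work of Lihn \cite{Lih}. In both settings the higher multiplicity of the following paragraph causes no singularities.

Area minimizing integral currents of higher codimension can be singular at points where a tangent cone is a plane of higher multiplicity. Almgren's theorem \cite{Alm,DS14,DS16} bounds the dimension of the singular set by $m-2$, but its proof rests on a frequency function which the mass does not control. A current of bounded mass may have arbitrarily many branch points, of arbitrarily high order, in a fixed ball. As far as we know, no a priori integral bound on $A$ was available in this setting, and for $m\geq3$ it was not known whether $A$ is locally integrable. Our main result gives such a bound for the optimal range of exponents. We write $A_T$ for the second fundamental form of the regular part of $T$, which has full $\|T\|$ measure.

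\begin{Theorem}\label{main}
Suppose $2\leq m<n$ and $k\geq0$ are integers, $0<p<2$ and $\Lambda<\infty$. Then there exists $\Gamma=\Gamma(m,n,k,p,\Lambda)<\infty$ with the following property.

If $T$ is an $m$ dimensional area minimizing current in $\oball(a,2r)\subseteq\Real{n}$ and $\|T\|(\oball(a,2r))\leq\Lambda r^m$, then
\[
\int_{\cball(a,r)}|\nabla^kA_T|^{p/(k+1)}\,d\|T\|\leq\Gamma r^{m-p}.
\]
In particular, $\int_{\cball(a,r)}|A_T|^p\,d\|T\|\leq\Gamma r^{m-p}$.
\end{Theorem}

Whenever $n-m\geq2$, the mass bounds neither the $L^2$ norm nor the weak $L^2$ norm of $A_T$; see \ref{example}.

We prove \ref{main} together with a statement that can replace Allard's theorem in higher multiplicity. An area minimizing current that is uniformly close to a smooth minimal disc need not be a graph over it. Nevertheless, its curvature is close to that of the disc. Below, $\bm{\xi}_M$ is the nearest point projection onto $M$.

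\begin{Theorem}\label{flat}
Suppose $m,n,k,p,\Lambda$ are as in \ref{main} and
\begin{equation}\label{exponents}
\sigma=\frac{p}{k+1},\qquad q=\min\Big\{\frac{2-p}{2},\frac{\sigma}{k+3}\Big\}.
\end{equation}
Then there exist $\varepsilon>0$ and $\Gamma<\infty$, depending only on $m,n,k,p,\Lambda$, with the following property. Assume that
\begin{enumerate}
\item $M$ is a minimal submanifold which is the graph of a function $\varphi$ on the ball of radius $16$ about $0$ in $\Real{m}$, with $\varphi(0)=0$, $\Der\varphi(0)=0$ and $|\Der^2\varphi|\leq\varepsilon$;
\item $T$ is area minimizing in $\oball(0,16)$ and $\|T\|(\oball(0,16))\leq\Lambda$;
\item $0<h\leq\varepsilon$, and $\dist(z,M)\leq h$ for $z\in\spt T\cap\oball(0,8)$.
\end{enumerate}
Then
\[
\int_{\cball(0,1)}|\nabla^kA_T-(\nabla^kA_M)\circ\bm{\xi}_M|^\sigma\,d\|T\|\leq\Gamma h^q.
\]
\end{Theorem}

\begin{Corollary}\label{corollary}
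Suppose $U\subseteq\Real{n}$ is open and $T$ is area minimizing in $U$.
\begin{enumerate}
\item The varifold associated with $T$ is a curvature varifold in the sense of Hutchinson \cite{Hut}. Its generalized second fundamental form is $A_T$, and it belongs to $L^p_{\mathrm{loc}}(\|T\|)$ for every $p<2$.
\item Let $T_i$ be area minimizing in $U$ with locally uniformly bounded masses, and let $T_i\to T$ weakly. Let $\phi(z,X)$ be continuous, vanish for $z$ outside a compact subset of $U$, and satisfy $|\phi(z,X)|\leq C(1+|X|^{p/(k+1)})$ for some $0<p<2$. Then
\[
\int\phi(z,\nabla^kA_{T_i}(z))\,d\|T_i\|z\to\int\phi(z,\nabla^kA_T(z))\,d\|T\|z .
\]
\end{enumerate}
\end{Corollary}

Here is an outline of the proof. The estimates of \cite{CN,NV} bound the volume of a neighbourhood of the set where the curvature is large. No such bound holds in our setting (see \ref{example}), because that set can be almost dense. We therefore weight each ball according to how far the sheets of $T$ are from one another. If $T$ lies within distance $hr$ of a minimal disc in a ball of radius $r$, we give the ball the weight $r^{m-p}h^q$. When $h$ is small, we straighten the disc and divide the normal coordinates by $h$. The result is close to a Dir-minimizing multiple valued function $u$, and there are three cases.
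\begin{itemize}
\item If $u$ is a multiple of one harmonic function, we can choose a much better disc. Then $h$ drops, and so does the total weight.
\item Otherwise, the set where all values of $u$ coincide has dimension at most $m-2$. We cover it by small balls and keep the disc. The total weight drops because $p+q<2$.
\item Away from that set, $T$ splits into currents of lower multiplicity, to which induction applies.
\end{itemize}
We never need to know that the blow-up $u$ is nontrivial. For this reason the flat case requires neither a center manifold nor a frequency estimate, and the constants depend only on the mass. Almgren's theorem is used, as a black box, away from the flat case.

Several ingredients are taken from earlier work. Comparison with exact minimal graphs, in place of planes, appears in Savin \cite{Sav} and in \cite{BDF}. Lemma \ref{compactness} adapts the harmonic approximation of De Lellis and Spadaro \cite{DS14} to almost minimizers, and \ref{height} is a curved version of the height bounds in \cite{Spo,DMS}. Coverings of the set of points of maximal multiplicity are used in \cite{Alm,DS11}. Induction on the number of sheets by splitting also underlies the Sobolev estimates of Parusi\'nski and Rainer for roots of polynomials \cite{PR}. What is new here is the weighted covering argument and the estimates it yields.

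We work in Euclidean space only. We do not decide whether the mass bounds $\int|A|$ for general stationary integral varifolds, nor whether each individual area minimizing current has $A_T\in L^2_{\mathrm{loc}}$.

\section{Notation and preliminary results}\label{section 2}

We fix $m,n,k,p$ as in \ref{main} and $\sigma,q$ as in \eqref{exponents}. Note that $m-p-q>m-2$ and, since $\sigma<2$,
\begin{equation}\label{triangle}
|X+Y|^\sigma\leq2|X|^\sigma+2|Y|^\sigma .
\end{equation}
Open and closed balls in $\Real{n}$ are written $\oball(a,r)$ and $\cball(a,r)$. We put $d=n-m$, write points of $\Real{n}=\Real{m}\times\Real{d}$ as $(x,y)$, and let $\mathbf{p}(x,y)=x$. Open balls in $\Real{m}$ and $\Real{d}$ are written $B_r(x)$ and $B^d_r(y)$, and $C_r(x)=B_r(x)\times\Real{d}$. The centre is omitted when it is $0$. We write $|E|=\Leb{m}(E)$ and $\omega_m=|B_1|$. Unless stated otherwise, constants $C$ and $c$ depend only on $m,n,k,p$ and the multiplicity bound $Q$.

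For a smooth submanifold $M$ we regard $\nabla^kA_M(z)$ as an element of $\bigotimes^{k+3}\Real{n}$. It is a smooth function of the $(k+2)$-jet of any parametrization of $M$ at $z$.

\subsection{Area minimizing currents}

\emph{For this subsection see \cite{Fed,Sim}.}

A locally integral $m$ dimensional current $T$ in an open set $U$ is \emph{area minimizing in $U$} if $\partial T=0$ in $U$ and $\|T\|(W)\leq\|T+Z\|(W)$ whenever $W\Subset U$ is open and $Z$ is an integral cycle with compact support in $W$. In that case $\mass(T\restrict E)\leq\mass(T\restrict E+Z)$ for every Borel set $E\Subset U$ and every such $Z$. The set of points near which $\spt T$ is a smooth embedded submanifold is $\Reg T$, and $\Sing T=\spt T\setminus\Reg T$. We use the following facts.
\begin{enumerate}[(C1)]
\item \emph{Monotonicity.} The ratio $\|T\|(\oball(z,t))/(\omega_mt^m)$ is nondecreasing in $t$, and it is at least $1$ if $z\in\spt T$.
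\item \emph{Compactness} \cite[34.5]{Sim}. A sequence $T_i$ of area minimizing currents in $U$ with locally bounded masses has a subsequence converging to an area minimizing $T$, with $\|T_i\|\to\|T\|$. By (C1), the distance to $\spt T$ tends to zero uniformly on the part of $\spt T_i$ lying in any compact subset of $U$.
\item \emph{Almgren's theorem} \cite{Alm,DS14,DS16}. The Hausdorff dimension of $\Sing T$ is at most $m-2$.
\item \emph{Isoperimetric inequality.} A compactly supported integral $(m-1)$-cycle $Y$ bounds an integral current of mass at most $C\mass(Y)^{m/(m-1)}$, supported in the convex hull of $\spt Y$.
\end{enumerate}

\begin{Definition}
Suppose $Q\geq0$ is an integer. We say that $T$ is \emph{of class $Q$ at $(a,r)$} if it is area minimizing in an open set containing $\oball(a,8r)$ and
\[
\|T\|(\oball(z,t))\leq(Q+\tfrac12)\omega_mt^m\quad\text{whenever }\oball(z,t)\subseteq\oball(a,8r).
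\]
\end{Definition}

This property passes to $(b,s)$ whenever $\oball(b,8s)\subseteq\oball(a,8r)$. By (C1), a current of class $0$ vanishes in $\oball(a,8r)$.

\subsection{Multiple valued functions}

\emph{For this subsection see \cite{DS11,DS14,DS15}.}

Let $\cA_Q$ be the space of unordered $Q$-tuples in $\Real{d}$, with its usual metric $\cG$. Let $\tau_a$ be the translation of all $Q$ points by $a\in\Real{d}$, and let $\Dir(u,E)=\int_E|\Der u|^2$.
\begin{enumerate}[(D1)]
\item There is a bi-Lipschitz embedding $\bm{\iota}$ of $\cA_Q$ into a Euclidean space, and a Lipschitz retraction $\bm{\rho}$ of that space onto the image \cite[2.1]{DS11}. Every $v\in W^{1,2}(B_3,\cA_Q)$ is the $L^2$ limit of Lipschitz maps $\tilde v$ with $|\Der\tilde v|\to|\Der v|$ in $L^2$ \cite[4.4]{DS11}.
\item Dir-minimizing functions are continuous. There is $\beta=\beta(m,Q)>0$ such that $\Dir(u,B_t)\leq Ct^{m-2+\beta}\Dir(u,B_2)$ for $t\leq1$, whenever $u$ is Dir-minimizing in $B_2$ \cite[3.9, 3.10]{DS11}.
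\item If $u$ is Dir-minimizing in a ball, then either $u=Q\cur{v}$ with $v$ harmonic, or the relatively closed set of points at which all $Q$ values of $u$ coincide has Hausdorff dimension at most $m-2$ \cite[3.22]{DS11}.
\item \emph{Concentration compactness} \cite{DS14}. Suppose $\sup_i\Dir(g_i,B_3)<\infty$. Along a subsequence there are finitely many $u^j\in W^{1,2}(B_3,\cA_{Q_j})$ with $\sum Q_j=Q$, and vectors $a_i^j$ with $|a_i^j-a_i^l|\to\infty$ for $j\neq l$, such that $\cG(g_i,\sum_j\tau_{a_i^j}u^j)\to0$ in $L^2$. Moreover
\[
\textstyle\sum_j\Dir(u^j,W)\leq\liminf_i\Dir(g_i,W\setminus J_i)
\]
whenever $W\subseteq B_3$ is open and $|J_i|\to0$.
\item The graph $\mathbf{G}_f$ of a Lipschitz map $f:B_r\to\cA_Q$ is an integer rectifiable current without boundary in $C_r$. If $\Lip f\leq1$, then \cite{DS15}
\[
\|\mathbf{G}_f\|(E\times\Real{d})=Q|E|+\tfrac12\big(1+O((\Lip f)^2)\big)\Dir(f,E).
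\]
\end{enumerate}

We call an integer rectifiable current $S$ of finite mass and bounded support \emph{$Q$-sheeted over $B_r(x)$} if $\partial S=0$ in $C_r(x)$ and $\mathbf{p}_\#(S\restrict C_r(x))=Q\cur{B_r(x)}$. Let $\tau_0$ be the unit $m$-vector orienting $\Real{m}$. The \emph{excess} of $S$ is the nonnegative measure
\[
e_S(E)=\|S\|(E\times\Real{d})-Q|E|=\int_{E\times\Real{d}}(1-\vec S\bullet\tau_0)\,d\|S\| .
\]
If the slice $\langle S,\mathbf{p},x'\rangle$ has the form $\sum_{l=1}^Q\cur{(x',y_l)}$, we put $S(x')=\sum_l\cur{y_l}\in\cA_Q$. When we speak of convergence in measure of such maps, this includes that the measure of the set where they are undefined tends to zero. The following is the Lipschitz approximation of \cite{DS14} for general currents. It requires no minimality.
\begin{enumerate}[(D6)]
\item Suppose $Q\geq1$, $S$ is $Q$-sheeted over $B_{4r}(x)$, $e_S(B_{4r}(x))\leq Er^m$, $0<\lambda\leq c$ and $E\leq c\lambda^2$. Then there are $f:B_{3r}(x)\to\cA_Q$ and a Borel set $K\subseteq B_{3r}(x)$ such that
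\[
\Lip f\leq C\lambda,\qquad S=\mathbf{G}_f\ \text{ on }K\times\Real{d},\qquad|B_{3r}(x)\setminus K|\leq CE\lambda^{-2}r^m .
\]
\end{enumerate}
Finally, $S$ is \emph{$\eta$-minimal in $C_r(x)$} if $\mass(S\restrict C_r(x))\leq\mass(S\restrict C_r(x)+Z)+\eta$ for every integral $m$-cycle $Z$ with compact support in $C_r(x)$.

\subsection{Minimal discs}

\begin{Definition}
A \emph{minimal disc at $(a,r)$ of curvature at most $\kappa$} is a minimal submanifold
\[
M=\{a+w+\varphi(w):w\in P,\ |w|<16r\},
\]
where $P$ is an $m$ dimensional subspace, $\varphi$ is smooth with values in $P^\perp$, $\varphi(0)=0$, $\Der\varphi(0)=0$ and $r|\Der^2\varphi|\leq\kappa$. If moreover $h>0$ and
\[
\dist(z,M)\leq hr\quad\text{for }z\in\spt T\cap\oball(a,8r),
\]
we call $(T,M)$ a \emph{$(\kappa,h)$-pair at $(a,r)$}.
\end{Definition}

We always assume $\kappa\leq\kappa_0$, where $\kappa_0=\kappa_0(m,n)>0$ is small. Normalize $(a,r)=(0,1)$ and $P=\Real{m}$. Then $\varphi$ solves the minimal surface system $g^{\mu\nu}(\Der\varphi)\partial_{\mu\nu}\varphi=0$, and Schauder estimates give $\|\varphi\|_{\mathcal{C}^j(B_{15})}\leq C_j\kappa$ for every $j$. The projection $\bm{\xi}_M$ is smooth on $\oball(0,4)$, with bounded derivatives of every order. We abbreviate
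\[
\cK_T=\nabla^kA_T\ \text{ on }\Reg T,\qquad\cK_M=(\nabla^kA_M)\circ\bm{\xi}_M\ \text{ on }\oball(a,4r).
\]
In the normalized situation, $|\cK_M|\leq C$.

We will pass to smaller discs in the following way. Let $M'$ be a minimal graph over $B_{7/4}$, or over a larger concentric ball, whose first and second derivatives on $B_{7/4}$ are bounded by a small number $\kappa$. Let $b\in M'$ with $|\mathbf{p}(b)|\leq5/4$, and let $r\leq1/100$. Writing $M'$ as a graph over its tangent plane at $b$, we see that
\begin{equation}\label{subdisc}
M'\text{ contains a minimal disc at }(b,r)\text{ of curvature at most }Cr\kappa .
\end{equation}
This disc contains $M'\cap\oball(b,16r)$. Hence every point of $\oball(b,8r)$ has the same nearest point on the disc as on $M'$.

\begin{Definition}
A compact set $K\subseteq\Reg T$ is \emph{$s$-regular} if, for every $z\in K$, the set $\spt T$ contains a graph
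\[
\{z+w+f(w):w\in\Tan(\spt T,z),\ |w|<s\},
\]
where $f$ is smooth with values in the normal space, $f(0)=0$, $\Der f(0)=0$, and $s^{j-1}|\Der^jf|\leq1$ for $j=1,\ldots,k+3$.
\end{Definition}

Every compact subset of $\Reg T$ is $s$-regular for some $s>0$, and then also for every smaller $s$.

\begin{Lemma}\label{jets}
Suppose $K$ is $1$-regular and $z\in K\cap\cball(0,1)$. Then $|\cK_T(z)|\leq C$. If $(T,M)$ is a $(\kappa_0,h)$-pair at $(0,1)$, then
\[
|\cK_T(z)-\cK_M(z)|\leq Ch^{1/(k+3)} .
\]
\end{Lemma}

\begin{proof}
The first assertion is clear, and it implies the second unless $h$ is small. Let $\psi(w)=z+w+f(w)$ for $|w|<1$. The maps $\psi$ and $\bm{\xi}_M\circ\psi$ are bounded in $\mathcal{C}^{k+3}$ and differ by at most $h$. By interpolation they differ by at most $Ch^{1/(k+3)}$ in $\mathcal{C}^{k+2}$. For small $h$, the map $\bm{\xi}_M\circ\psi$ therefore parametrizes $M$ near $\bm{\xi}_M(z)$. The assertion follows by comparing the $(k+2)$-jets at $0$.
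\end{proof}

\section{Blow-up along a minimal disc}\label{section 3}

In this section we show that an area minimizing current at distance $h$ from a nearly flat minimal disc is described, up to an error $o(h)$, by a Dir-minimizing function. No relation is assumed between $h$ and the curvature of the disc. We begin with a compactness statement in flat coordinates.

\begin{Lemma}\label{compactness}
Suppose $Q\geq1$, $0<\delta_i\to0$, $S_i$ is $Q$-sheeted over $B_4$, $e_{S_i}(B_4)\leq\delta_i^2$, and $S_i$ is $\eta_i$-minimal in $C_4$ with $\eta_i=o(\delta_i^2)$.

Then, along a subsequence, there are Dir-minimizing functions $u^j:B_2\to\cA_{Q_j}$ with $\sum Q_j=Q$, and vectors $a_i^j$ with $|a_i^j-a_i^l|\to\infty$ for $j\neq l$, such that on $B_2$
\[
\delta_i^{-2}e_{S_i}\to\tfrac12\sum_j|\Der u^j|^2\Leb{m}\ \text{ weakly},\qquad
\cG\Big(\delta_i^{-1}S_i(\cdot),\sum_j\tau_{a_i^j}u^j\Big)\to0\ \text{ in measure}.
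\]
\end{Lemma}

\begin{proof}
Apply (D6) with $\lambda_i=\delta_i^{1/(2m)}$ to obtain $f_i$ and $K_i$, and put $g_i=\delta_i^{-1}f_i$. We have $|B_3\setminus K_i|\leq C\delta_i^2\lambda_i^{-2}$. Using (D5) on $K_i$ and the Lipschitz bound off $K_i$, we get $\Dir(g_i,B_3)\leq C$. Choose $u^j$ and $a_i^j$ by (D4). This gives the convergence in measure.

Pass to a subsequence along which $\delta_i^{-2}e_{S_i}\to\mu$ and $|\Der g_i|^2\Leb{m}\to\nu$ weakly in $B_3$. By (D5), and by (D4) with $J_i=B_3\setminus K_i$,
\begin{equation}\label{lsc}
\tfrac12\sum_j|\Der u^j|^2\Leb{m}\leq\mu .
\end{equation}
Fix $r\in(2,3)$ with $\nu(\partial B_r)=0$. We claim that
\begin{equation}\label{competitor}
\mu(B_r)\leq\tfrac12\sum_j\Dir(v^j,B_r)
\end{equation}
whenever the maps $v^j\in W^{1,2}(B_3,\cA_{Q_j})$ agree with $u^j$ outside $B_r$. Taking $v^j=u^j$ then gives equality in \eqref{lsc} on $B_r$, and \eqref{competitor} then shows that each $u^j$ is Dir-minimizing. So it suffices to prove the claim.

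Fix $s>0$ with $r+2s<3$. Fix Lipschitz approximations $\tilde v^j$ of $v^j$ as in (D1), and put $v_i=\sum_j\tau_{a_i^j}\tilde v^j$. Take $\chi:\Real{m}\to[0,1]$ with $\chi=0$ on $B_r$, $\chi=1$ outside $B_{r+s}$ and $|\Der\chi|\leq2/s$. Define
\[
w_i=\bm{\iota}^{-1}\circ\bm{\rho}\big(\chi\,\bm{\iota}(g_i)+(1-\chi)\,\bm{\iota}(v_i)\big).
\]
Then $w_i=v_i$ on $B_r$ and $w_i=g_i$ outside $B_{r+s}$. In between,
\begin{equation}\label{interpolation}
|\Der w_i|\leq C\big(|\Der g_i|+|\Der v_i|+s^{-1}\cG(g_i,v_i)\big).
\end{equation}
The function $\cG(g_i,v_i)$ is bounded in $L^2$ and has Lipschitz constant $O(\lambda_i/\delta_i)$. Its supremum is therefore $O(\lambda_i/\delta_i)$, and so $\Lip(\delta_iw_i)\to0$.

The mass of $S_i-\mathbf{G}_{f_i}$ in $C_3$ is at most $C\delta_i^2\lambda_i^{-2}$. By slicing, there is $t_i\in(r+s,r+2s)$ such that the cycle
\[
Y_i=\partial\big((S_i-\mathbf{G}_{f_i})\restrict C_{t_i}\big)
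\]
has mass at most $Cs^{-1}\delta_i^{2-1/m}$. Since $(2m-1)/(m-1)>2$, (C4) gives $Y_i=\partial R_i$ with $\mass(R_i)=o(\delta_i^2)$ and $\spt R_i\subseteq C_3$. We test the $\eta_i$-minimality with the cycle
\[
Z=\mathbf{G}_{\delta_iw_i}\restrict C_{t_i}+R_i-S_i\restrict C_{t_i}.
\]
By (D5) we obtain $\delta_i^{-2}e_{S_i}(B_{t_i})\leq(\frac12+o(1))\Dir(w_i,B_{t_i})+o(1)$. Let $D_s$ be the closed annulus $\overline{B}_{r+2s}\setminus B_r$. Letting $i\to\infty$ and using \eqref{interpolation}, we find
\[
\mu(B_r)\leq\tfrac12\sum_j\Dir(\tilde v^j,B_r)+C\nu(D_s)+C\sum_j\int_{D_s}\big(|\Der\tilde v^j|^2+s^{-2}\cG(\tilde v^j,u^j)^2\big).
\]
Now let $\tilde v^j\to v^j$ and then $s\to0$. This proves \eqref{competitor}.
\end{proof}

For the rest of this section, $T$ is of class $Q$ at $(0,1)$ and $(T,M)$ is a $(\kappa,h)$-pair at $(0,1)$, with $P=\Real{m}$ and with $\kappa,h$ small in terms of $m,n,Q$. Let $\nu_1,\ldots,\nu_d$ be the orthonormal normal frame of $M$ obtained by the Gram--Schmidt process from the normal components of the last $d$ coordinate vectors. Define
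\[
\Phi(x,y)=(x,\varphi(x))+\sum_{l=1}^dy_l\nu_l(x)\quad\text{on }B_{15}\times B^d_1 .
\]
Then $\Phi$ is a diffeomorphism onto its image and $\|\Phi-\mathrm{id}\|_{\mathcal{C}^3}\leq C\kappa$. On $B_7\times B^d_{1/2}$ we have $\dist(\Phi(x,y),M)=|y|$ and
\begin{equation}\label{Phi}
|\Phi(x,y)-(x,\varphi(x)+y)|\leq C\kappa|y| .
\end{equation}
The \emph{straightened current} is
\[
S=(\Phi^{-1})_\#\big(T\restrict\Phi(B_7\times B^d_{1/2})\big).
\]
It is supported in $\{|y|\leq h\}$ and has no boundary in $C_7$. By the constancy theorem, after possibly replacing $T$ by $-T$, it is $\bar Q$-sheeted over $B_7$ for some integer $\bar Q\geq0$. Comparing $\bar Q|B_4|\leq\|S\|(C_4)$ with the mass ratio bound for $T$ gives $\bar Q\leq Q$.

\begin{Lemma}\label{straight}
The straightened current has the following properties.
\begin{enumerate}
\item If $B_r(x)\subseteq B_6$, then $S$ is $C\kappa\big(e_S(B_r(x))+h^2r^m\big)$-minimal in $C_r(x)$.
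\item $e_S(B_5)\leq Ch^2$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Let $J(x)$ be the area element of the graph of $\varphi$. For a unit simple $m$-vector $\tau$, define $R(x,y,\tau)$ by
\[
\big|\textstyle\bigwedge_m\Der\Phi(x,y)\,\tau\big|=J(x)\,\tau\bullet\tau_0+(1-\tau\bullet\tau_0)+R(x,y,\tau).
\]
The derivatives of $R$ in $(y,\tau)$ of order at most two are bounded by $C\kappa$. At $(y,\tau)=(0,\tau_0)$ we have $R=0$. The derivative in $\tau$ vanishes there, because $\Der\Phi(x,0)$ maps $\Real{m}$ and $\Real{d}$ onto orthogonal subspaces. The derivative in $y$ vanishes there, because it is the first variation of the area element of $M$ in a normal direction and $M$ is minimal. Since $|\tau-\tau_0|^2=2(1-\tau\bullet\tau_0)$, it follows that
\[
|R(x,y,\tau)|\leq C\kappa\,(1-\tau\bullet\tau_0+|y|^2).
\]

Let $Z$ be an integral cycle with compact support in $C_r(x)$. We may assume that $\spt Z\subseteq\{|y|\leq h\}$, because the nearest point projection onto this convex set fixes $S$ and does not increase mass. Let $S'$ be either $S\restrict C_r(x)$ or $S\restrict C_r(x)+Z$, and put $e(S')=\mass(S')-\bar Q|B_r(x)|$. In both cases $\mathbf{p}_\#S'=\bar Q\cur{B_r(x)}$. Therefore
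\[
\Big|\mass(\Phi_\#S')-\bar Q\int_{B_r(x)}J-e(S')\Big|\leq C\kappa\big(e(S')+h^2r^m\big).
\]
Since $T$ is area minimizing, the first choice of $S'$ gives the smaller value of $\mass(\Phi_\#S')$. This proves (1).

(2) Let $5\leq t<t'\leq6$. Choose a smooth $\chi:\Real{m}\to[0,1]$ with $\chi=0$ on $B_t$, with $1-\chi$ compactly supported in $B_{t'}$, and with $|\Der\chi|\leq2/(t'-t)$. Put $\Psi(x,y)=(x,\chi(x)y)$. Over $B_t$ the current $\Psi_\#S$ equals $\bar Q\cur{B_t}$.

The differential of $\Psi$ is the sum of $\mathrm{diag}(I,\chi I)$ and a map of rank at most one, whose norm is at most $h|\Der\chi|$ on $\spt S$. Hence, on $\spt S$,
\[
\textstyle\bigwedge_m\Der\Psi\,\tau=(\tau\bullet\tau_0)\tau_0+\tau',\qquad\tau'\perp\tau_0,\qquad|\tau'|\leq C(|\tau-\tau_0|+h|\Der\chi|).
\]
Treating the cases $\tau\bullet\tau_0\geq\frac12$ and $\tau\bullet\tau_0<\frac12$ separately, we obtain
\[
\big|\textstyle\bigwedge_m\Der\Psi\,\tau\big|-\tau\bullet\tau_0\leq C(1-\tau\bullet\tau_0)+Ch^2|\Der\chi|^2 .
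\]
We now apply (1) in $C_{t'}$ with $Z=\Psi_\#S-S$. Since $\mass(S)\leq C$ and $\kappa$ is small, this gives
\[
e_S(B_t)\leq C_1\big(e_S(B_{t'})-e_S(B_t)\big)+Ch^2(t'-t)^{-2}.
\]
Add $C_1e_S(B_t)$ to both sides and divide by $1+C_1$. The standard iteration lemma \cite[V.3.1]{Gia} then yields (2).
\end{proof}

Convergence in measure is not enough for our purposes, since we must split the current exactly wherever the values of the blow-up separate. The next lemma rules out thin necks between the sheets.

\begin{Lemma}\label{height}
There exist $0<\alpha\leq\frac12$ and $0<\theta<\frac18$, depending only on $m,n,Q$, such that the following holds for every integer $j\geq0$.

Suppose $\bar Q\geq1$, $h$ is sufficiently small in terms of $m,n,Q,j$, and $(x,y)\in\spt S$ with $x\in B_3$. Then there is a set of points $x'\in B_{2\theta^j}(x)$, of measure at least $\omega_m(\theta^j/2)^m$, at which $S(x')$ is defined and
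\[
\dist(y,\spt S(x'))\leq Ch\theta^{j\alpha}.
\]
The constant $C$ does not depend on $j$.
\end{Lemma}

\begin{proof}
Choose $\alpha\leq\frac12$ so that $4\alpha$ is at most the exponent $\beta$ of (D2) for every multiplicity up to $Q$. Then choose $\theta$ so small that
\[
\Dir(u,B_{4\theta})\leq\tfrac12\theta^{m-2+2\alpha}\Dir(u,B_2)
\]
for all Dir-minimizers of such multiplicities. Arguing by contradiction with \ref{compactness}, we find $\varepsilon_1>0$ with the following property. If $S'$ is $\bar Q$-sheeted over $B_4$, $e_{S'}(B_4)\leq E\leq\varepsilon_1$, and $S'$ is $\varepsilon_1E$-minimal in $C_4$, then
\begin{equation}\label{decay}
e_{S'}(B_{4\theta})\leq\theta^{m-2+2\alpha}E .
\end{equation}

Put $\rho_l=\theta^l/2$ and $E_l=C_0h^2\theta^{l(2\alpha-2)}$. Here $C_0\geq1$ is chosen by \ref{straight}(2) so that $e_S(B_5)\leq E_0\rho_0^m$. Suppose that
\begin{equation}\label{iterate}
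e_S(B_{4\rho_l}(x))\leq E_l\rho_l^m
\end{equation}
and $E_l\leq\varepsilon_1$. Dilate $S$ about $(x,0)$ by the factor $1/\rho_l$. Since $h^2\leq E_l$, the dilated current is $C\kappa E_l$-minimal in $C_4$ by \ref{straight}(1). As $\kappa$ is small, \eqref{decay} gives \eqref{iterate} for $l+1$. Thus \eqref{iterate} holds as long as $E_l\leq\varepsilon_1$.

We next choose, in this order and depending only on $m,n,Q$, a small $\eta>0$ with $2\eta<\omega_m\theta^m$, a large $L$, and a small $\varepsilon_2\leq\varepsilon_1$. We do so in such a way that, whenever $E_l\leq\varepsilon_2$, (D6) applies with $\lambda^2=LE_l$ and gives $f_l:B_{3\rho_l}(x)\to\cA_{\bar Q}$ and $K_l$ with
\[
\rho_l\Lip f_l\leq Ch\theta^{l\alpha},\qquad|B_{3\rho_l}(x)\setminus K_l|\leq\eta\rho_l^m .
\]
We also require $Q\eta+\varepsilon_2<4^{-m}\omega_m$.

Let $N$ be the last index with $E_N\leq\varepsilon_2$. For small $h$ we have $N\geq j$. If $l<N$, the set $K_l\cap K_{l+1}$ has positive measure, and $f_l=f_{l+1}$ almost everywhere on it. Hence
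\begin{equation}\label{chain}
\cG(f_l(x),f_{l+1}(x))\leq Ch\theta^{l\alpha}.
\end{equation}

By (C1) for $T$, we have $\|S\|(\oball((x,y),\rho_N))\geq4^{-m}\omega_m\rho_N^m$. On the other hand, the mass of $S$ over $B_{3\rho_N}(x)\setminus K_N$ is at most $(Q\eta+\varepsilon_2)\rho_N^m$. So this ball meets the graph of $f_N$. Since $E_N\geq\theta^2\varepsilon_2$, we have $\rho_N\leq C\rho_NE_N^{1/2}\leq Ch\theta^{N\alpha}$. Consequently
\[
\dist(y,\spt f_N(x))\leq Ch\theta^{N\alpha}.
\]
Summing \eqref{chain} over $j\leq l<N$ and using the Lipschitz bound for $f_j$, we obtain the assertion for almost every $x'\in K_j$.
\end{proof}

\begin{Theorem}\label{blowup}
Suppose $T_i$ is of class $Q$ at $(0,1)$, and $(T_i,M_i)$ is a $(\kappa_i,h_i)$-pair at $(0,1)$ with $\kappa_i\to0$ and $h_i\to0$. Suppose the straightened currents $S_i$ are all $\bar Q$-sheeted, with $\bar Q\geq1$.

Then there is a Dir-minimizing function $u:B_2\to\cA_{\bar Q}$, all of whose values have norm at most $1$, such that along a subsequence $h_i^{-1}S_i(\cdot)\to u$ in measure on $B_2$ and
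\begin{equation}\label{uniform}
\sup\big\{\dist(y/h_i,\spt u(x)):(x,y)\in\spt S_i,\ |x|\leq\tfrac32\big\}\to0 .
\end{equation}
\end{Theorem}

\begin{proof}
By \ref{straight}, Lemma \ref{compactness} applies with $\delta_i=Ch_i$. Since $|y|\leq h_i$ on $\spt S_i$, the vectors $a_i^j$ are bounded. So there is only one index $j$, and we may assume that the vectors converge. This gives $u$ and the convergence in measure.

Let $(x_i,y_i)\in\spt S_i$ with $|x_i|\leq3/2$, and fix a large $j$. The sets given by \ref{height} have measure bounded below independently of $i$. We can therefore pick $x_i'\in B_{2\theta^j}(x_i)$ with
\[
\dist(y_i,\spt S_i(x_i'))\leq Ch_i\theta^{j\alpha},\qquad\cG(h_i^{-1}S_i(x_i'),u(x_i'))\to0 .
\]
Hence $\limsup_i\dist(y_i/h_i,\spt u(x_i))$ is at most $C\theta^{j\alpha}$ plus the modulus of continuity of $u|\overline{B}_{7/4}$ at $2\theta^j$. Now let $j\to\infty$.
\end{proof}

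\section{Two covering lemmas}\label{section 4}

In this section a \emph{covering} of $T$ is a finite family of balls $\cball(b_l,r_l)$, with $|b_l|\leq2$ and $0<r_l\leq1/100$, whose union contains $\spt T\cap\cball(0,1)$, together with a partition of the indices into two sets $I$ and $I'$. If $T$ is of class $Q$ at $(0,1)$, then it is of class $Q$ at every $(b_l,r_l)$.

\begin{Lemma}[Main Lemma]\label{flat covering}
Suppose $Q\geq1$, $\delta>0$ and $0<\varepsilon'\leq\kappa_0$. Then there exist $0<\varepsilon\leq\varepsilon'$ and $N<\infty$ with the following property.

Let $T$ be of class $Q$ at $(0,1)$, and let $(T,M)$ be an $(\varepsilon,h)$-pair at $(0,1)$ with $h\leq\varepsilon$. Then there are a covering of $T$ by at most $N$ balls, minimal discs $M_l$, and numbers $0<h_l\leq Nh$ such that
\begin{enumerate}
\item $(T,M_l)$ is an $(\varepsilon,h_l)$-pair at $(b_l,r_l)$;
\item $|\cK_{M_l}-\cK_M|\leq Nh$ on $\spt T\cap\cball(b_l,r_l)$;
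\item $\sum_{l\in I}r_l^{m-p}h_l^q\leq\delta h^q$;
\item if $l\in I'$, then $h_l\leq\varepsilon'$, and in $\oball(b_l,8r_l)$ the current $T$ is a sum of at most $Q$ currents of class $Q-1$ at $(b_l,r_l)$ with pairwise disjoint supports.
\end{enumerate}
\end{Lemma}

\begin{proof}
Suppose not. Then there are $\varepsilon_i\to0$ and $(\varepsilon_i,h_i)$-pairs $(T_i,M_i)$, with $h_i\leq\varepsilon_i$, for which the conclusion fails with $\varepsilon=\varepsilon_i$ and $N=i$. After a rotation we may assume that $M_i$ is the graph of $\varphi_i$ over $B_{16}$. We may also assume that the straightened currents $S_i$ are all $\bar Q$-sheeted. We shall construct the required objects for large $i$ in a subsequence, with $N$ independent of $i$. This is a contradiction.

If $\bar Q=0$, then $\|S_i\|(C_5)\leq Ch_i^2$ by \ref{straight}(2). By (C1), $\spt T_i\cap\cball(0,1)$ is then empty for large $i$, and there is nothing to do. So let $\bar Q\geq1$, and take $u$ from \ref{blowup}.

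Below we cover $\overline{B}_{5/4}$ by finitely many balls $B_{r_l/2}(x_l)$, independent of $i$, with $x_l\in\overline{B}_{5/4}$ and $r_l\leq r_*$. Here $r_*\leq1/100$ is a small constant depending only on $m,n,k$. The centres $b_l$ depend on $i$ and converge to $(x_l,0)$. Since $\Phi_i\to\mathrm{id}$ and $h_i\to0$, the balls $\cball(b_l,r_l)$ cover $\spt T_i\cap\cball(0,1)$ for large $i$. By (D3) there are two cases.

\medskip\noindent\emph{Case 1: $u=\bar Q\cur{v}$, with $v$ harmonic in $B_2$ and $|v|\leq1$.}
Let $B=B_{7/4}$ and consider the map
\[
\mathcal{F}:\mathcal{C}^{k+3,1/2}(\overline B)\to\mathcal{C}^{k+1,1/2}(\overline B)\times\mathcal{C}^{k+3,1/2}(\partial B),\qquad
\mathcal{F}(\psi)=\big(g^{\mu\nu}(\Der\psi)\partial_{\mu\nu}\psi,\ \psi|\partial B\big).
\]
It is smooth, and its differential at $0$ is the isomorphism $\psi\mapsto(\Delta\psi,\psi|\partial B)$. So it has a smooth inverse near $0$. We have $\varphi_i\to0$ in $\mathcal{C}^{k+3,1/2}(\overline B)$ and $\mathcal{F}(\varphi_i)=(0,\varphi_i|\partial B)$. Therefore
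\[
\psi_i=\mathcal{F}^{-1}\big(0,(\varphi_i+h_iv)|\partial B\big)
\]
solves the minimal surface system, and
\begin{equation}\label{new disc}
h_i^{-1}(\psi_i-\varphi_i)\to v\quad\text{in }\mathcal{C}^{k+3}(\overline B).
\end{equation}
In particular $\|\psi_i\|_{\mathcal{C}^2}\leq C\varepsilon_i$ for large $i$, with $C=C(m,n,k)$. If $(x,y)\in\spt S_i$ and $|x|\leq3/2$, then \eqref{uniform}, \eqref{Phi} and \eqref{new disc} give, uniformly,
\begin{equation}\label{better}
\Phi_i(x,y)=(x,\psi_i(x))+o(h_i).
\end{equation}

Take any finite cover as above with all $r_l=r_*$, and put every index in $I$. Let $b_l=(x_l,\psi_i(x_l))$, and let $M_l$ be the disc at $(b_l,r_*)$ contained in the graph of $\psi_i$. By \eqref{subdisc}, its curvature is at most $\varepsilon_i$ if $r_*$ is small. Choose $\gamma>0$ with $\sum_lr_*^{m-p}\gamma^q\leq\delta$, and use the height $\gamma h_i$ for each ball. Then (3) holds, and (1) holds for large $i$ by \eqref{better}.

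For (2), note that the nearest points on $M_l$ and on $M_i$ of a point of $\spt T_i\cap\cball(b_l,r_*)$ are at most $Ch_i$ apart. The functions $\psi_i$ and $\varphi_i$ are bounded in $\mathcal{C}^{k+3}$ and differ by at most $Ch_i$ in that norm. So their $(k+2)$-jets at these two points differ by at most $Ch_i$.

\medskip\noindent\emph{Case 2: the compact set $\Sigma$ of points of $\overline{B}_{5/4}$ at which all values of $u$ coincide has dimension at most $m-2$.}
For all indices we let $b_l=(x_l,\varphi_i(x_l))$, we let $M_l\subseteq M_i$ be the disc at $(b_l,r_l)$ given by \eqref{subdisc}, and we use the height $h_i/r_l$. Then (1) holds if $r_*$ is small, and the left side of (2) vanishes. It remains to choose the balls.

Since $m-p-q>m-2$, we can cover $\Sigma$ by finitely many balls $B_{r_l/2}(x_l)$, $l\in I$, with $x_l\in\Sigma$, $r_l\leq r_*$ and $\sum_{l\in I}r_l^{m-p-q}\leq\delta$. This gives (3).

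Now let $x_0\in\overline{B}_{5/4}\setminus\Sigma$. Write $u(x_0)=\sum_jQ_j\cur{y^j}$ with distinct $y^j$ and $1\leq Q_j\leq\bar Q-1$, and let $3\gamma$ be the least distance between these points. Choose $0<\rho\leq1/4$ with $\cG(u(x),u(x_0))<\gamma/2$ on $B_\rho(x_0)$. By \eqref{uniform}, for large $i$ the support of $S_i$ over $B_\rho(x_0)$ lies in the sets
\[
B_\rho(x_0)\times B^d_{\gamma h_i}(h_iy^j),
\]
whose closures are disjoint. The restrictions $S_i^j$ of $S_i$ to these sets have no boundary in $C_\rho(x_0)$. By the constancy theorem and the convergence in measure, $S_i^j$ is $Q_j$-sheeted over $B_\rho(x_0)$. The excesses of the $S_i^j$ are nonnegative and add up to that of $S_i$. Hence, for Borel sets $E\subseteq B_\rho(x_0)$,
\[
\|S_i^j\|(E\times\Real{d})\leq Q_j|E|+Ch_i^2 .
\]

Put $b=(x_0,\varphi_i(x_0))$. In $\oball(b,\rho/2)$ the currents $T_i^j=(\Phi_i)_\#S_i^j$ have disjoint supports and add up to $T_i$. They have no boundary there and are restrictions of $T_i$, so they are area minimizing there. Uniformly for $z\in\oball(b,\rho/4)$,
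\[
\|T_i^j\|(\oball(z,\rho/4))\leq(Q_j+o(1))\,\omega_m(\rho/4)^m .
\]
By (C1), for large $i$ each $T_i^j$ is of class $Q-1$ at $(b,r)$, where $r=\min\{r_*,\rho/32\}$.

Finitely many of the balls $B_{r/2}(x_0)$ cover the compact set $\overline{B}_{5/4}\setminus\bigcup_{l\in I}B_{r_l/2}(x_l)$. We index them by $I'$. Since $h_i/r_l\to0$, (4) holds for large $i$.
\end{proof}

\begin{Lemma}\label{general covering}
Suppose $Q\geq1$, $\delta>0$ and $0<\varepsilon\leq\kappa_0$. Then there exists $N<\infty$ such that every $T$ of class $Q$ at $(0,1)$ has a covering by at most $N$ balls with the following properties.
\begin{enumerate}
\item $\sum_{l\in I}r_l^{m-p}\leq\delta$.
\item For each $l\in I'$ there is an $(\varepsilon,h_l)$-pair $(T,M_l)$ at $(b_l,r_l)$ with $h_l\leq\varepsilon$, and
\[
\textstyle\sum_{l\in I'}r_l^{m-p}(h_l/\varepsilon)^q\leq\delta .
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
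Otherwise there are currents $T_i$ for which the conclusion fails with $N=i$. By (C2) we may assume that $T_i\to T$ in $\oball(0,8)$. Since $m-p>m-2$, by (C3) we can cover the compact set $\Sing T\cap\cball(0,1)$ by finitely many open balls $\oball(b_l,r_l)$, $l\in I$, which satisfy (1).

The rest of $\spt T\cap\cball(0,1)$ is a compact subset of $\Reg T$. We cover it by finitely many open balls $\oball(b_l,r_l)$, $l\in I'$, centred on it. We take them so small that $\spt T\cap\oball(b_l,9r_l)$ lies in a minimal disc $M_l$ at $(b_l,r_l)$ of curvature at most $\varepsilon$.

By (C2), all these balls together cover $\spt T_i\cap\cball(0,1)$ for large $i$, and for $l\in I'$ the pair $(T_i,M_l)$ is an $(\varepsilon,o(1))$-pair at $(b_l,r_l)$. So (2) holds for large $i$, with a number of balls independent of $i$. This is a contradiction.
\end{proof}

\section{Proof of theorems \ref{main} and \ref{flat}}\label{section 5}

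For a Borel set $K\subseteq\Reg T$ define the scale invariant quantities
\begin{align*}
\cN(T;K,a,r)&=r^{p-m}\int_{K\cap\cball(a,r)}|\cK_T|^\sigma\,d\|T\|,\\
\cN(T,M;K,a,r)&=r^{p-m}\int_{K\cap\cball(a,r)}|\cK_T-\cK_M|^\sigma\,d\|T\| .
\end{align*}
We omit $(a,r)$ when it equals $(0,1)$. We prove the following statement by induction on $Q$.

\begin{quote}
$(\mathrm{P}_Q)$ \ There exist $0<\varepsilon_Q\leq\kappa_0$ and $\Gamma_Q<\infty$ such that $\cN(T;\Reg T)\leq\Gamma_Q$ for every $T$ of class $Q$ at $(0,1)$. If moreover $(T,M)$ is an $(\varepsilon_Q,h)$-pair at $(0,1)$ with $h\leq\varepsilon_Q$, then $\cN(T,M;\Reg T)\leq\Gamma_Qh^q$.
\end{quote}

The statement $(\mathrm{P}_0)$ is trivial. Let $Q\geq1$ and assume $(\mathrm{P}_{Q-1})$. Let $\varepsilon$ be given by \ref{flat covering} with $\delta=1/8$ and $\varepsilon'=\varepsilon_{Q-1}$. Then apply \ref{general covering} with this $\varepsilon$ and $\delta=1/8$. From now on, constants $C$ may also depend on $\varepsilon$, on $\Gamma_{Q-1}$ and on the two numbers $N$. They do not depend on the parameter $s$ introduced next.

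For $s>0$, let $\Gamma(s)\in[0,\infty]$ be the least number such that
\[
\cN(T;K)\leq\Gamma(s)\qquad\text{and}\qquad\cN(T,M;K)\leq\Gamma(s)(h/\varepsilon)^q
\]
whenever $T$ is of class $Q$ at $(0,1)$, $K$ is $s$-regular and, for the second inequality, $(T,M)$ is an $(\varepsilon,h)$-pair at $(0,1)$ with $h\leq\varepsilon$. Since $q\leq\sigma/(k+3)$, Lemma \ref{jets} gives $\Gamma(1)<\infty$. We claim that
\begin{equation}\label{recursion}
\Gamma(s)\leq\tfrac12\Gamma(2s)+C\quad\text{for every }s>0.
\end{equation}

Let $T$ be of class $Q$ at $(0,1)$, let $K$ be $s$-regular, and let $\cball(b_l,r_l)$ be a ball of one of the two coverings. After dilation by $1/r_l\geq2$, the set $K$ is $2s$-regular. Hence
\begin{equation}\label{child general}
\cN(T;K,b_l,r_l)\leq\Gamma(2s).
\end{equation}
If $(T,M_l)$ is an $(\varepsilon,h_l)$-pair at $(b_l,r_l)$, with any $h_l>0$, then
\begin{equation}\label{child flat}
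\cN(T,M_l;K,b_l,r_l)\leq(2\Gamma(2s)+C)(h_l/\varepsilon)^q .
\end{equation}
For $h_l\leq\varepsilon$ this follows from the definition of $\Gamma(2s)$. For $h_l>\varepsilon$ it follows from \eqref{triangle}, \eqref{child general} and the bound on $\cK_{M_l}$.

\medskip\noindent\emph{The estimate for pairs.}
Let $(T,M)$ be an $(\varepsilon,h)$-pair with $h\leq\varepsilon$, and take the covering from \ref{flat covering}. By \eqref{triangle} and \ref{flat covering}(2),
\[
\cN(T,M;K)\leq2\sum_lr_l^{m-p}\cN(T,M_l;K,b_l,r_l)+Ch^\sigma .
\]
By \eqref{child flat} and \ref{flat covering}(3), the indices in $I$ contribute at most
\[
2\cdot\tfrac18\,(2\Gamma(2s)+C)(h/\varepsilon)^q
\]
to the right side. For $l\in I'$, apply $(\mathrm{P}_{Q-1})$ to each of the currents in \ref{flat covering}(4), paired with $M_l$. Their supports are disjoint, so
\[
\cN(T,M_l;K,b_l,r_l)\leq Q\Gamma_{Q-1}h_l^q\leq Ch^q .
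\]
There are at most $N$ such indices, $r_l^{m-p}\leq1$ and $q\leq\sigma$. We conclude that
\[
\cN(T,M;K)\leq\big(\tfrac12\Gamma(2s)+C\big)(h/\varepsilon)^q .
\]

\medskip\noindent\emph{The estimate for general currents.}
Take the covering from \ref{general covering}. For $l\in I$ we use \eqref{child general}. For $l\in I'$ we use \eqref{triangle}, the bound on $\cK_{M_l}$ and the definition of $\Gamma(2s)$. This gives
\[
\cN(T;K)\leq\sum_{l\in I}r_l^{m-p}\Gamma(2s)+\sum_{l\in I'}r_l^{m-p}\big(2\Gamma(2s)(h_l/\varepsilon)^q+C\big)\leq\tfrac38\Gamma(2s)+C .
\]

These two estimates prove \eqref{recursion}. It follows that $\Gamma(2^{-j})\leq\Gamma(1)+2C$ for every $j\geq0$. Every compact subset of $\Reg T$ is $2^{-j}$-regular for some $j$. Exhausting $\Reg T$ by compact sets, we obtain $(\mathrm{P}_Q)$ with $\varepsilon_Q=\varepsilon$.

\medskip
Under the hypotheses of \ref{flat}, (C1) shows that $T$ is of class $Q$ at $(0,1)$ for some $Q=Q(m,\Lambda)$. So \ref{flat} follows from $(\mathrm{P}_Q)$. Under the hypotheses of \ref{main}, (C1) shows that $T$ is of class $Q$ at $(b,r/16)$ for every $b\in\cball(a,r)$, again with $Q=Q(m,\Lambda)$. Covering $\cball(a,r)$ by a bounded number of balls $\cball(b,r/16)$, we obtain \ref{main} from $(\mathrm{P}_Q)$. \qed

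\begin{proof}[Proof of Corollary \ref{corollary}]
(1) On $\Reg T$ let $\Pi$ be the orthogonal projection onto the tangent plane, and put $B_{ijl}=\sum_t\Pi_{it}\Der_t\Pi_{jl}$. This tensor and $A_T$ determine each other, and $|B|\leq C|A_T|$. We must show that
\begin{equation}\label{Hutchinson}
\int\Big(\sum_j\Pi_{ij}\frac{\partial\phi}{\partial z_j}+\sum_{j,l}B_{ijl}\frac{\partial\phi}{\partial\Pi_{jl}}+\sum_jB_{jij}\,\phi\Big)\,d\|T\|=0
\end{equation}
for every $\phi(z,\Pi)$ of class $\mathcal{C}^1$ with compact support in $z$.

The multiplicity is locally constant on $\Reg T$. So \eqref{Hutchinson} follows from the divergence theorem if $\phi$ vanishes near $\Sing T$. By (C3) we have $\Haus{m-1}(\Sing T)=0$, and by (C1) we have $\|T\|(\oball(z,t))\leq Ct^m$ locally. Hence there are smooth $\zeta_\nu:\Real{n}\to[0,1]$ which vanish near the relevant compact part of $\Sing T$ and satisfy $\zeta_\nu\to1$ almost everywhere for $\|T\|$ and $\int|\Der\zeta_\nu|\,d\|T\|\to0$. Apply \eqref{Hutchinson} to $\zeta_\nu\phi$. Since $A_T\in L^1_{\mathrm{loc}}(\|T\|)$ by \ref{main}, dominated convergence gives \eqref{Hutchinson} for $\phi$.

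(2) By \ref{main} with an exponent between $p$ and $2$, the integrands are uniformly integrable. We may therefore assume that $\phi$ is bounded and uniformly continuous. The closed set $\Sing T$ is $\|T\|$ null and $\|T_i\|\to\|T\|$. Using a partition of unity, we may thus assume that $\phi$ is supported in a small ball about a point of $\Reg T$, in a neighbourhood of which $\spt T$ is a minimal disc $M$ of small curvature. By (C2) and \ref{flat}, $\int|\cK_{T_i}-\cK_M|^\sigma\,d\|T_i\|\to0$ on this ball. The function $z\mapsto\phi(z,\cK_M(z))$ is continuous, and $\cK_M=\cK_T$ on $\spt T$. So the assertion follows from $\|T_i\|\to\|T\|$.
\end{proof}

We finish by showing that the range $p<2$ cannot be enlarged.

\begin{Example}\label{example}
For an integer $N\geq1$ and $\epsilon>0$, let $T_{N,\epsilon}$ be the current of integration over the smooth complex curve
\[
\{(z,w)\in\mathbf{C}^2:w^2=\epsilon(z^N-2^{-N})\}.
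\]
It is area minimizing by Wirtinger's inequality. For fixed $N$ and $\epsilon\to0$, it converges to the plane $\{w=0\}$ with multiplicity two. Its mass in $\oball(0,2)$ is therefore at most $9\pi$ when $\epsilon$ is small in terms of $N$.

Let $z_1,\ldots,z_N$ be the zeros of $z^N-2^{-N}$, and put $c_j=\epsilon Nz_j^{N-1}$. All $c_j$ have the same modulus $t$. In the coordinates $z=z_j+c_jZ$, $w=c_jW$, the curve converges smoothly on compact sets to the parabola $W^2=Z$ as $\epsilon\to0$. Hence there is an absolute constant $c>0$ such that, for small $\epsilon$,
\[
\|T_{N,\epsilon}\|\big(\cball(0,3/4)\cap\{|A|>c/t\}\big)\geq cNt^2 .
\]
The square of the weak $L^2$ norm of $A$ is thus at least $c^3N$, while the mass is bounded independently of $N$. Taking the product with $\Real{m-2}$ gives the same conclusion for all $m\geq2$ and $n\geq m+2$.

One may also replace $z^N-2^{-N}$ by a polynomial whose simple zeros form a fine grid. Then, for any given $r>0$ and small $\epsilon$, the $r$-neighbourhood of $\{|A|>1/r\}$ contains the whole support in $\cball(0,1)$. So the volume estimates of \cite{CN,NV} for such neighbourhoods have no analogue in higher codimension.
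\end{Example}

\end{document}
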